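\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Nm}{N}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\begin{document}

\title[Horocycle lifts and congruences modulo perfect powers]{Horocycle lifts and roots of quadratic congruences modulo perfect powers}
\author{Claude}
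\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Delta$ be a non-square integer and let $k\ge2$. Starting from the Fourier analysis of non-linear horocycle lifts due to Browning and Vinogradov, we prove that the roots of $\nu^2\equiv\Delta \bmod n^k$ are equidistributed with a power saving. This comes from a bound for Kloosterman fractions whose entries are arbitrary coprime binary forms. As applications we treat Linnik's problem on sums of Kloosterman sums for square moduli, and we count small solutions of the negative Pell equation.
\end{abstract}

\subjclass[2020]{11L07 (11L05, 11K38, 11D09, 37A17)}

\maketitle

\section{Introduction}

The roots of a quadratic congruence are equidistributed as the modulus varies. Hooley \cite{H63} proved this with a power saving, and Bykovski\u\i\ \cite{By} improved the exponent by spectral methods. Strong estimates of this kind underlie the work of Duke, Friedlander and Iwaniec \cite{DFI} and T\'oth \cite{To} on prime moduli. All of these arguments draw on sums in which the modulus runs over an arithmetic progression. Here we obtain a power saving when the modulus is confined to the squares, the cubes, or the perfect powers of any fixed exponent.

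Fix an integer $\Delta$ that is not a square, and put
\[
\rho_h(N)=\sum_{\substack{\nu\bmod N\\ \nu^2\equiv\Delta\bmod N}}e\left(\frac{h\nu}{N}\right).
\]
The problem is to beat the trivial bound $O(X)$ for the sum of $\rho_h(n^k)$ over $n\le X$. When $k\ge2$, the usual parametrisation of the roots leads to exponential sums that are too short to be completed. Methods based on the Chinese remainder theorem \cite{H64,KS} are far more flexible, but they save only a power of $\log X$. We know of no earlier power saving for any $k\ge2$. Our first result supplies one for every $k$.

\begin{theorem}\label{th:roots}
Let $k\ge2$ and $\delta_k=1/(2k(2k-1))$. Let $w$ be a smooth function supported in $[\frac12,2]$. For $X\ge1$ and integers $0<|h|\le X^{1/8}$ we have
\[
\sum_{(n,2\Delta)=1}w(n/X)\,\rho_h(n^k)\ll_{\Delta,k,\eps}\|w\|_{C^7}X^{1-\delta_k+\eps}.
\]
The fractions $\nu/n^k$ with $\nu^2\equiv\Delta\bmod n^k$, $n\le X$ and $(n,2\Delta)=1$ have discrepancy $O_{\Delta,k,\eps}(X^{-\delta_k/8+\eps})$ in $\R/\Z$.
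\end{theorem}

For square moduli the first bound is $X^{11/12+\eps}$.

\medskip

Theorem \ref{th:roots} is deduced from a general statement about modular inverses. Let $F,G\in\Z[x_1,x_2]$ be non-constant binary forms with no common factor over $\Q$. Given a primitive $\bm v\in\Z^2$ with $F(\bm v)\ne0$, write $G(\bm v)/F(\bm v)=b/a$ in lowest terms and set
\[
\theta(\bm v)=\bar b/a\in\R/\Z,\qquad\text{where }\ b\bar b\equiv1\bmod a.
\]
Let $\cV$ be the set of such $\bm v$ that lie in a prescribed union of residue classes to a fixed modulus.

\begin{theorem}\label{th:forms}
Assume that $d=\deg F+\deg G\ge4$, and put $\eta=2/(d(d-1))$. Let $W$ be a smooth function supported in $[-1,1]^2$. For $U\ge1$ and integers $0<|h|\le U^{1/4}$ we have
\[
\sum_{\bm v\in\cV}W(\bm v/U)\,e(h\theta(\bm v))\ll_{F,G,\cV,\eps}\|W\|_{C^7}U^{2-\eta+\eps}.
\]
If $W$ is replaced by the indicator function of a convex subset of $[-1,1]^2$, then the sum is $O_{F,G,\cV,\eps}(U^{2-\eta/8+\eps})$.
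\end{theorem}

The sum has about $U^2$ terms, while its moduli are as large as $U^{\deg F}$. The closest earlier work concerns $F=x_1^2$ and $G=x_2^2$, a case which arises in Fouvry's study \cite{Fo} of the Pell equation. Completion gives a power saving there only if the two variables differ in size by a power. For variables of equal size, Bourgain \cite{Bo15} saved a power of $\log U$, and Xi \cite{Xi} saved a power of $U$ when the modulus has only small prime factors.

The idea behind the proof comes from Browning and Vinogradov \cite{BV}, who build on Str\"ombergsson \cite{St} and on Elkies and McMullen \cite{EM}. They lift a closed horocycle along a parabola to a torus bundle over $\SL(2,\Z)\backslash\SL(2,\R)$. They then expand in Fourier modes on the fibre and group the modes into $\SL(2,\Z)$-orbits. Near a rational point of the horocycle, the curvature of the lift gives each mode an arithmetic phase of the shape $e(-nq_1^2/4q_2)$.

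We run this argument in the opposite direction, in the group $\SL(2,\R)\ltimes\Sym^{d-2}(\R^2)$. The parabola becomes a rational normal curve of degree $d-1$. It turns out that $e(h\theta(\bm v))$ is the phase of a single Fourier mode on this lift, and we spread that mode over its orbit. The resulting sum is not complete, so Weil's bound is unavailable. We estimate it by the large sieve, in the manner of Bombieri and Iwaniec \cite{BI}. The mean value that this requires comes from decoupling, as it does in Bourgain's work \cite{Bo17} on their method.

We do not expect our exponents to be sharp. In particular, only one coordinate of the lift is used to separate the points to which the large sieve is applied.

\medskip

Our first application is to the Kloosterman sums $S(a,b;c)$. Linnik's problem asks for cancellation when these are summed over $c$, and Kuznetsov \cite{Ku} obtained a power saving when $c$ runs over all integers. For square moduli, bounding each term separately gives no more than $O(X)$ for the sum below, or $O(X\log X)$ if $ab$ is a square.

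\begin{cor}\label{cor:kloos}
Let $a,b$ be non-zero integers. Then
\[
\sum_{\substack{c\le X\\ (c,2ab)=1}}\frac{S(a,b;c^2)}{c}=\kappa X+O_{a,b}\big(X^{1-1/200}\big),
\]
where $\kappa=\varphi(2ab)/(ab)$ if $ab$ is a square, and $\kappa=0$ otherwise.
\end{cor}

When $ab$ is not a square, the same proof gives a power saving over the moduli $c^{2j}$ for each fixed $j$.

Our second application is to the negative Pell equation $t^2-Du^2=-1$. Let $S^-(x,\alpha)$ be the number of $D\le x$ for which it has a solution in positive integers with $t+u\sqrt D\le D^{1/2+\alpha}$. For $\alpha\le\frac12$ this count is elementary, as in Hooley's theorem \cite{H84} for the positive equation, because $t$ then runs over complete sets of residues modulo $u^2$. Theorem \ref{th:roots} takes us past this point.

\begin{cor}\label{cor:pell}
For fixed $0<\alpha<6/11$ we have
\[
S^-(x,\alpha)=\frac{\alpha}{\pi}\sqrt x\log x+O_\alpha(\sqrt x).
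\]
\end{cor}

Section \ref{sec:lift} expresses $\theta$ in terms of the lift. Section \ref{sec:mean} contains the mean value and spacing estimates, which are combined in Section \ref{sec:bilinear} to prove Theorem \ref{th:forms}. Theorem \ref{th:roots} is derived in Section \ref{sec:roots}, and the two corollaries in Section \ref{sec:cor}.

\begin{notation}
We write $e(z)=e^{2\pi iz}$ and $\det(\bm x,\bm y)=x_1y_2-x_2y_1$. The norm $\|\cdot\|_{C^7}$ is the largest supremum of a partial derivative of order at most $7$. The value of $\eps>0$ may change from line to line. Implied constants may depend on $\eps$ and on the data fixed in the statement being proved. In Sections \ref{sec:lift}--\ref{sec:bilinear} we put
\[
m=d-2,\qquad \ell=m(m+1).
\]
A polynomial $\sum_{j=0}^m\xi_jx^{m-j}$ is identified with the vector $(\xi_0,\dots,\xi_m)$.
\end{notation}

\section{Farey decomposition and the lift}\label{sec:lift}

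In this section we turn the sum in Theorem \ref{th:forms} into a bilinear form. The first step is to find the Fourier mode that belongs to $F$ and $G$. It is the form $\xi$ in the following result.

\begin{lemma}\label{lem:cocycle}
There exist an integer $R\ge1$, a non-zero form $\xi\in\Z[y_1,y_2]$ of degree $m$, and a polynomial $B(\bm x,\bm y)$, homogeneous of degree $\deg F-1$ in $\bm x$ and $m+1$ in $\bm y$, with the following properties. The function $f(\bm x,\bm y)=B(\bm x,\bm y)/F(\bm x)$ satisfies
\begin{equation}\label{eq:cocycle}
f(\bm x,\bm y)-f(\bm x,\bm y-z\bm x)=\int_0^z\xi(\bm y-\tau\bm x)\,d\tau\qquad(z\in\R).
\end{equation}
If $\bm v,\bm y\in\Z^2$ have $\det(\bm v,\bm y)=\sigma\in\{\pm1\}$ and $F(\bm v)\neq0$, then
\begin{equation}\label{eq:theta}
\theta(\bm v)\equiv\lambda f(\bm v,\bm y)+\mu\bmod 1,
\end{equation}
where $\lambda\in\Q^\times$ and $\mu\in\Q$ depend only on $\sigma$ and on the classes of $\bm v,\bm y$ modulo $R$.
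\end{lemma}

\begin{proof}
Let $R$ be the absolute value of the resultant of $F$ and $G$. The map $(A,B)\mapsto AF+BG$, from pairs of forms of degrees $\deg G-1$ and $\deg F-1$ to forms of degree $d-1$, has determinant $\pm R\neq0$. Hence there are integral polynomials $A_0,B_0$, of these degrees in $\bm x$ and of degree $m+1$ in $\bm y$, such that
\begin{equation}\label{eq:bezout}
A_0(\bm x,\bm y)F(\bm x)+B_0(\bm x,\bm y)G(\bm x)=R\det(\bm x,\bm y)^{m+1}.
\end{equation}
The operator $\mathcal D=x_1\partial_{y_1}+x_2\partial_{y_2}$ annihilates the right hand side, so $(\mathcal DA_0)F+(\mathcal DB_0)G=0$. Since $F,G$ are coprime and $\mathcal DB_0$ has degree $\deg F$ in $\bm x$, it follows that
\[
\mathcal DB_0=\xi_0(\bm y)F(\bm x),\qquad \mathcal DA_0=-\xi_0(\bm y)G(\bm x),
\]
for a rational form $\xi_0$ of degree $m$.

Suppose that $\xi_0=0$. Then $B_0$ is unchanged by $\bm y\mapsto\bm y-(y_1/x_1)\bm x$, whence
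\[
x_1^{m+1}B_0(\bm x,\bm y)=\det(\bm x,\bm y)^{m+1}B_0(\bm x,(0,1)).
\]
Thus $\det(\bm x,\bm y)^{m+1}$ divides $B_0$. As $B_0$ has degree less than $m+1$ in $\bm x$, it must vanish. The same argument gives $A_0=0$, contradicting \eqref{eq:bezout}. So $\xi_0\ne0$. We take $(\xi,B)$ to be a positive integer multiple of $(\xi_0,B_0)$ for which $\xi$ is integral. Then $\mathcal Df=\xi(\bm y)$, which integrates to \eqref{eq:cocycle}.

For the last part, put $g=\gcd(F(\bm v),G(\bm v))$ and $(a,b)=(F(\bm v),G(\bm v))/g$. By \eqref{eq:bezout} we have $g\mid R$, so $g$ is determined by $\bm v\bmod R$. Evaluating at $(\bm v,\bm y)$, we have $A_0a+B_0b=R'$, where $R'=\sigma^{m+1}R/g$. Choose integers with $a^*a+b^*b=1$. Then
\[
(A_0,B_0)=R'(a^*,b^*)+t(-b,a)
\]
for some $t\in\Z$. Since $(a,b)$ is primitive, $t\bmod R'$ is determined by $A_0,B_0,a,b$ modulo $R'$, and so by $\bm v,\bm y$ modulo $R$. Finally,
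\[
\theta(\bm v)\equiv\frac{b^*}{a}=\frac{g}{R'}\cdot\frac{B_0(\bm v,\bm y)}{F(\bm v)}-\frac t{R'}\bmod 1,
\]
which has the shape \eqref{eq:theta}.
\end{proof}

For instance, if $F=x_1^2$ and $G=x_2^2$, then $B=y_1^2(3x_1y_2-x_2y_1)$ and $\xi=6y_1y_2$.

We now make some reductions in Theorem \ref{th:forms}. Split $W$ smoothly according to the dyadic size of $|\bm v|$. The vectors with $|\bm v|\ll U^{3/4}$ contribute $O(\|W\|_{C^7}U^{3/2})$, which is acceptable. Rescale each remaining piece, split it into four sectors, and apply a signed permutation of the coordinates. It then suffices to prove the smooth bound when $U$ is large and
\begin{equation}\label{eq:reduce}
\|W\|_{C^7}\le1,\qquad \operatorname{supp}W\subset\{\tfrac15\le x_1\le2,\ |x_2|\le2x_1\},\qquad 0<|h|\le U^{1/3}.
\end{equation}
Put $L=U^{2/d}$ and $Q=U^{m/d}$. These parameters satisfy
\begin{equation}\label{eq:param}
LQ=U,\qquad L^m=Q^2,\qquad Q^{2/\ell}=U^{\eta},\qquad |h|\le Q^{2/3}.
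\end{equation}

Consider the fractions in $[-3,3]$ with denominator at most $L$. Let $\cG$ be the set of pairs $\gamma=(\bm r,\bm s)$ of primitive vectors such that $r_2/r_1$ and $s_2/s_1$ are neighbours in this sequence, labelled so that $0<r_1<s_1$. Then
\[
\sigma=\det(\bm r,\bm s)=\pm1,\qquad L/2<s_1\le L.
\]
Write $\cG(C)$ for the set of pairs with $C/2<r_1\le C$, where $C\le2L$ is a power of $2$. Each fraction has at most two neighbours, so $\#\cG(C)\ll C^2$.

A primitive $\bm v$ with $W(\bm v/U)\ne0$ has $v_1>L$, so its slope lies strictly between two neighbours. It therefore has a unique representation
\begin{equation}\label{eq:farey}
\bm v=p\bm r+q\bm s,\qquad \gamma\in\cG,\quad p,q\ge1,\quad (p,q)=1.
\end{equation}
Conversely, every vector \eqref{eq:farey} is primitive. If $\gamma\in\cG(C)$ and $W(\bm v/U)\ne0$, then $p\le4U/C$ and $q\le4Q$.

Define $p^*,q^*$ by $pq^*-qp^*=1$ and $0\le q^*<q$. Let $\Phi(p,q)\in\R^{m+1}$ have coordinates
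\[
\Phi_j(p,q)=\int_0^{q^*/q}(p^*-\tau p)^j(q^*-\tau q)^{m-j}\,d\tau\qquad(0\le j\le m).
\]
The curve $z\mapsto\int_0^z(1,-\tau)^{\otimes m}d\tau$ lifts the closed horocycle to $\SL(2,\R)\ltimes\Sym^m(\R^2)$. The vector $\Phi(p,q)$ is its point above $z=q^*/q$, moved by the matrix with rows $(p^*,q^*)$ and $(p,q)$. Note that
\begin{equation}\label{eq:Phi0}
\Phi_0(p,q)=\frac{(q^*)^{m+1}}{(m+1)q}.
\end{equation}
For $m=1$ this would be the quadratic phase of \cite{BV}, up to normalisation. The orbit of our mode consists of the integral polynomials
\[
\xi_\gamma(x)=\xi(\bm r+x\bm s),
\]
whose coefficients are $O(L^m)=O(Q^2)$ for $\gamma\in\cG$.

\begin{lemma}\label{lem:phase}
Let $\bm v$ be as in \eqref{eq:farey}, with $|\bm v|\asymp U$ and $F(\bm v)\ne0$. Put $\bm y=p^*\bm r+q^*\bm s$. Then $\det(\bm v,\bm y)=\sigma$ and
\[
f(\bm v,\bm y)=\xi_\gamma\cdot\Phi(p,q)+O\big(U^{-1}+Qq^{-m-1}\big).
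\]
\end{lemma}

\begin{proof}
The first claim is clear. We have $\bm y-\tau\bm v=(p^*-\tau p)\bm r+(q^*-\tau q)\bm s$, and at $\tau=q^*/q$ this equals $\bm y_0=-\bm r/q$. Hence \eqref{eq:cocycle} gives
\[
f(\bm v,\bm y)=\xi_\gamma\cdot\Phi(p,q)+f(\bm v,\bm y_0).
\]
Let $\bm y_1$ be the component of $\bm y_0$ orthogonal to $\bm v$. Since $\det(\bm v,\bm y_0)=\sigma$, we have $|\bm y_1|=1/|\bm v|$. As $|F(\bm v)|\ge1$, it follows that $f(\bm v,\bm y_1)\ll U^{-\deg G}\le U^{-1}$. A second application of \eqref{eq:cocycle} yields
\[
f(\bm v,\bm y_0)-f(\bm v,\bm y_1)\ll\frac{|\bm y_0|^{m+1}}{|\bm v|}\ll\frac{L^{m+1}}{q^{m+1}U}=\frac{Q}{q^{m+1}},
\]
by \eqref{eq:param}.
\end{proof}

Let $Q_0=Q^{1-2/\ell}$. The number of $\bm v$ in our sum with $q\le Q_0$ is
\[
\ll\sum_CC^2\cdot\frac UC\cdot Q_0\ll ULQ_0=U^{2-\eta}.
\]
If $q>Q_0$, then $|h|$ times the error in Lemma \ref{lem:phase} is
\[
\ll U^{-2/3}+Q^{2/3-m+2/m}\ll U^{-2/3}+Q^{-1/3}\ll U^{-\eta},
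\]
since $m\ge2$ and $\ell\ge6$. There are only $O(1)$ primitive vectors with $F(\bm v)=0$, and these may be added or removed freely.

Finally, we fix $\sigma$ and the residue classes of $\bm r,\bm s,p,q,p^*,q^*$ modulo $R$ and modulo the modulus defining $\cV$. There are $O(1)$ choices. Each determines $\lambda$ and $\mu$ in \eqref{eq:theta}, and decides whether $\bm v$ lies in the prescribed classes. Up to an error $O(U^{2-\eta})$, the sum in Theorem \ref{th:forms} is therefore bounded by $O(\log U)$ expressions $|E|$, where
\begin{equation}\label{eq:E}
E=\sum_{(p,q)\in\mathcal P}\ \sum_{\gamma\in\cG'}W\left(\frac{p\bm r+q\bm s}U\right)e\big(\xi_\gamma\cdot h\lambda\Phi(p,q)\big).
\end{equation}
Here $\cG'\subset\cG(C)$ for some $C$, and $\mathcal P$ is a set of coprime pairs with $1\le p\le4U/C$ and $1\le q\le4Q$. The two ranges of summation are independent of each other.

\section{Mean values and spacing}\label{sec:mean}

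The purpose of this section is to study the frequencies $\xi_\gamma$ and the points $h\lambda\Phi(p,q)$ separately. For a trigonometric polynomial $S$ with real frequencies, let $\|S\|_\ell^\ell$ be the limiting mean of $|S|^\ell$ over large cubes. Since $\ell$ is even, this is a weighted count of additive relations between the frequencies. It is therefore unchanged when an invertible linear map is applied to them. For integral frequencies, $\|S\|_\ell$ is the usual norm on the torus.

Our main tool is the decoupling theorem of Bourgain, Demeter and Guth \cite{BDG}, in the formulation of \cite{GLYZ}. The curve
\[
\Gamma(t)=(x+t)^m-x^m,
\]
in the space of polynomials of degree less than $m$, is a linear image of $(t,\dots,t^m)$. Its $j$th derivative is a non-zero multiple of $(x+t)^{m-j}$. Let $K\ge1$, let $\beta\le1$ be a power of $2$, and partition $[0,1)$ into intervals $I=[t_I,t_I+\beta)$. Suppose that the frequencies of $S_I$ lie in the box
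\begin{equation}\label{eq:box}
\Big\{\Gamma(t_I)+\sum_{j=1}^mb_j(x+t_I)^{m-j}:\ |b_j|\le K\beta^j\Big\}.
\end{equation}
Then the theorem gives
\begin{equation}\label{eq:BDG}
\Big\|\sum_IS_I\Big\|_\ell\ll_{K,m,\eps}\beta^{-\eps}\Big(\sum_I\|S_I\|_\ell^2\Big)^{1/2}.
\end{equation}
(It is usually stated for $L^\ell(\R^m)$. To obtain \eqref{eq:BDG}, multiply by a Schwartz function whose Fourier support shrinks to the origin.) The inequality persists if the frequencies have one further, unrestricted coordinate. Indeed, one freezes the corresponding variable and then averages over it using Minkowski's inequality.

We need the analogue for the cone over $\Gamma$. The passage to the cone is the device of Pramanik and Seeger \cite{PS}; see also \cite{BD} and \cite{BGHS}. We give the proof in the form that we shall use.

\begin{lemma}\label{lem:cone}
Let $K\ge1$, $\Lambda>0$ and $0<\delta\le1$. Consider a family of $M$ polynomials
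\[
P_i(x)=\sum_{j=0}^ma_{i,j}(x+t_i)^{m-j},
\]
with $t_i\in[0,1)$, $\Lambda\le a_{i,0}\le2\Lambda$ and $|a_{i,j}|\le K\Lambda\delta^j$ for $j\ge1$. Assume that each interval of length $\delta$ contains $t_i$ for at most $N$ indices $i$. If $|c_i|\le1$, then
\[
\Big\|\sum_ic_ie(P_i\cdot\bm y)\Big\|_\ell\ll_{K,m,\eps}\delta^{-\eps}(MN)^{1/2}.
\]
\end{lemma}

\begin{proof}
Fix an integer $J>m/\eps$. Choose a power of two $\beta\le1$ with $\delta\le\beta^J<2^J\delta$. At the cost of a factor $O(\beta^{-m})=O(\delta^{-\eps})$, we may assume that $\Lambda\le a_{i,0}\le\Lambda(1+\beta^m)$ for all $i$. Write $S_I$ for the part of the sum with $t_i\in I$.

Let $I=[t_0,t_0+\beta^n)$ with $0\le n<J$. Apply the linear map
\[
P(x)\mapsto\Lambda^{-1}\beta^{-nm}P(\beta^nx-t_0)
\]
to the frequencies of $S_I$. Each becomes $\sum_ja_j'(x+t')^{m-j}$, where $t'=(t_i-t_0)/\beta^n\in[0,1)$ and
\[
a_0'=1+O(\beta^m),\qquad |a_j'|\le K(\delta/\beta^n)^j\le K\beta^j\quad(j\ge1).
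\]
Deleting the term in $x^m$ leaves
\[
\Gamma(t')+(a_0'-1)\Gamma(t')+\sum_{j=1}^ma'_j(x+t')^{m-j}.
\]
The middle term has coefficients $O(\beta^m)$. Expanding about the left endpoint of the interval of length $\beta$ that contains $t'$, we see that this polynomial lies in the corresponding box \eqref{eq:box}, with $O(K)$ in place of $K$. Hence \eqref{eq:BDG} gives
\[
\|S_I\|_\ell^2\ll\beta^{-2\eps}\sum_{I'\subset I}\|S_{I'}\|_\ell^2,
\]
where $I'$ runs over the intervals of length $\beta^{n+1}$ that partition $I$.

After $J$ such steps we have lost $O(\delta^{-2\eps})$ and have reached intervals of length $\beta^J\ll\delta$. For these we bound $\|S_I\|_\ell$ by the number of terms, which is $O(N)$. The squares of these numbers sum to $O(MN)$.
\end{proof}

The orbit of $\xi$ lies close enough to the cone for this result to apply.

\begin{lemma}\label{lem:orbit}
For any coefficients with $|c_\gamma|\le1$, we have
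\[
\Big\|\sum_{\gamma\in\cG(C)}c_\gamma e(\xi_\gamma\cdot\bm y)\Big\|_\ell\ll L^\eps C.
\]
\end{lemma}

\begin{proof}
Put $t=r_1/s_1\in(0,1)$ and $z=s_2/s_1$, and let $\psi(z)=\xi(1,z)$. Since $\bm r=t\bm s+(0,-\sigma/s_1)$, Taylor's formula gives
\[
\xi_\gamma(x)=\sum_{j=0}^ma_j(x+t)^{m-j},\qquad a_j=\frac{(-\sigma)^j}{j!}s_1^{m-2j}\psi^{(j)}(z).
\]
Let $\rho$ be the minimum of $1$ and the distances from $z$ to the complex zeros of $\psi$. If $\rho>0$, then $\psi^{(j)}(z)\ll\rho^{-j}|\psi(z)|$, and so
\begin{equation}\label{eq:aj}
a_j\ll|a_0|(\rho L^2)^{-j}.
\end{equation}

We claim that the number of $\gamma\in\cG(C)$ with $\rho\le\rho_0$ is $O(\rho_0C^2+1)$. This is clear if $\rho_0\ge1$. Otherwise we use the fact that $|r_2/r_1-z|=1/(r_1s_1)\ll C^{-2}$. It confines $r_2/r_1$ to $O(1)$ intervals of length $O(\rho_0+C^{-2})$. Fractions with denominator at most $C$ are $C^{-2}$-separated, and each has at most two neighbours, so the claim follows.

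In particular, only $O(1)$ terms have $\rho\le C^{-2}$. For the others, $a_0=\xi(\bm s)$ is a non-zero integer of size $O(L^m)$. We split them into $O(\log^2L)$ families according to the sign of $a_0$ and the dyadic sizes of $|a_0|$ and $\rho$. By conjugation we may assume that $a_0>0$.

A family with $\rho\asymp\rho_0\gg C^{-2}$ has $M\ll\rho_0C^2$ members. By \eqref{eq:aj}, it satisfies the hypotheses of Lemma \ref{lem:cone} with some $\delta\asymp(\rho_0L^2)^{-1}$. Distinct values of $t$ are $L^{-2}$-separated. Each value determines $r_1$ and $s_1$, and so arises from $O(1)$ pairs $\gamma$. Thus we may take $N\ll\rho_0^{-1}$, whence $MN\ll C^2$.
\end{proof}

It remains to show that the points of the lift do not cluster. This is where its non-linearity is used. Write $\lambda/(m+1)=u_1/u_2$ in lowest terms.

\begin{lemma}\label{lem:spacing}
Let $g\mid hu_1$ be positive, and let $Q_1\le4Q$ and $P\gg Q$. Consider the coprime pairs $(p,q)$ with $1\le p\le P$, $Q_1<q\le2Q_1$ and $\gcd(hu_1,q)=g$. Any cube of side $Q^{-2}$ in $\T^{m+1}$ contains $h\lambda\Phi(p,q)$ for $O(Q^\eps gP/Q_1)$ of these pairs.
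\end{lemma}

\begin{proof}
Take the coordinate \eqref{eq:Phi0} and multiply by $u_2$. We find that
\[
\frac{(hu_1/g)(q^*)^{m+1}}{q/g}
\]
lies in a given interval of length $O(Q^{-2})$ modulo $1$. This fraction is in lowest terms and has denominator $O(Q)$, so there are $O(1)$ possibilities for it modulo $1$. Each of them determines $q$, and determines $(q^*)^{m+1}$ modulo $q/g$. A unit modulo $q/g$ has $O(Q^\eps)$ roots of order $m+1$, and $pq^*\equiv1\bmod q$. Hence $p$ lies in one of $O(Q^\eps)$ classes modulo $q/g$. Each class contains $O(1+gP/Q_1)=O(gP/Q_1)$ admissible values.
\end{proof}

\section{The bilinear form}\label{sec:bilinear}

We are now in a position to estimate the sum $E$ in \eqref{eq:E}. Put $P=4U/C$, so that $P\gg Q$.

We begin by separating the variables in $W$. We have
\[
\frac{p\bm r+q\bm s}U=\frac{pC}U\cdot\frac{\bm r}C+\frac qQ\cdot\frac{\bm s}L.
\]
The six real quantities $pC/U$, $q/Q$, $\bm r/C$, $\bm s/L$ lie in a fixed bounded set. Regard $W$ as a function of them and multiply it by a fixed smooth cutoff that equals $1$ on this set. By \eqref{eq:reduce}, the Fourier transform of the product is $O((1+|\bm\omega|)^{-7})$, which is integrable on $\R^6$. Fourier inversion therefore shows that
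\[
E\ll\sup_S\sum_{(p,q)\in\mathcal P}\big|S(h\lambda\Phi(p,q))\big|,
\]
where the supremum is over the sums $S(\bm y)=\sum_{\gamma\in\cG(C)}c_\gamma e(\xi_\gamma\cdot\bm y)$ with $|c_\gamma|\le1$.

Split $\mathcal P$ into sets $\mathcal P'$ on which $Q_1<q\le2Q_1$ and $\gcd(hu_1,q)=g$. There are $O(U^\eps)$ of these, and $\#\mathcal P'\ll PQ_1/g$.

Recall the large sieve in several variables \cite{Hu}. Let $S_1$ be a trigonometric polynomial on $\T^{m+1}$ with frequencies $O(H)$, and take a family of points with at most $N$ in any cube of side $1/H$. Then the sum of $|S_1|^2$ over these points is $O(NH^{m+1}\|S_1\|_2^2)$. We apply this with $S_1=S^{\ell/2}$ and $H=Q^2$. Lemmas \ref{lem:orbit} and \ref{lem:spacing} give
\[
\sum_{(p,q)\in\mathcal P'}\big|S(h\lambda\Phi(p,q))\big|^\ell\ll U^\eps\,\frac{gP}{Q_1}\,Q^{2(m+1)}C^\ell.
\]
Now $Q^{2(m+1)/\ell}=Q^{2/m}=L$. By H\"older's inequality and \eqref{eq:param}, it follows that
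\begin{align*}
\sum_{(p,q)\in\mathcal P'}\big|S(h\lambda\Phi(p,q))\big|
&\ll U^\eps\left(\frac{PQ_1}g\right)^{1-1/\ell}\left(\frac{gP}{Q_1}\right)^{1/\ell}LC\\
&\ll U^\eps\,PC\,L\,Q^{1-2/\ell}\\
&\ll U^{2-\eta+\eps}.
\end{align*}
This proves the first part of Theorem \ref{th:forms}.

For the second part, convolve the indicator function with a smooth bump of width $1/Z$, where $Z=U^{\eta/8}$. By convexity, this changes the sum by $O(U^2/Z)$. The new weight is supported in $[-2,2]^2$ and has $C^7$-norm $O(Z^7)$. The first part, with $2U$ in place of $U$, now gives
\[
O\big(U^2/Z+Z^7U^{2-\eta+\eps}\big)=O(U^{2-\eta/8+\eps}),
\]
and Theorem \ref{th:forms} follows.

\section{Proof of Theorem \ref{th:roots}}\label{sec:roots}

We use the classical parametrisation of roots by binary quadratic forms, as in \cite{H63}, phrased in terms of ideals. Let $\cO=\Z[\sqrt\Delta]$. Write $\alpha^\iota$ for the conjugate of $\alpha$, and $\Nm\alpha=\alpha\alpha^\iota$. Call an ideal \emph{primitive} if it is not divisible by a rational integer greater than $1$.

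Let $(n,2\Delta)=1$. The primitive ideals of norm $n$ are the lattices $I=[n,\nu+\sqrt\Delta]$ with $\nu^2\equiv\Delta\bmod n$. They are invertible, with $II^\iota=(n)$. By Hensel's lemma, $\nu$ lifts uniquely to a root modulo $N=n^k$. With this choice of $\nu$ we have
\begin{equation}\label{eq:power}
I^k=[N,\nu+\sqrt\Delta].
\end{equation}
Indeed, for each prime $p\mid n$ we have $\cO\otimes\Z_p\cong\Z_p\times\Z_p$, and $\nu+\sqrt\Delta$ has one coordinate a unit and the other divisible by $N$. Thus $\rho_h(n^k)$ is the sum of $e(h\nu/N)$ over the primitive ideals $I$ of norm $n$.

We treat each of the finitely many classes of invertible ideals separately. Choose an integral ideal $\fa$ in the inverse class, together with $\Z$-bases $\alpha_1,\alpha_2$ of $\fa$ and $\beta_1,\beta_2$ of $\fa^k$. Then $I=\alpha\fa^{-1}$, where $\alpha=v_1\alpha_1+v_2\alpha_2$ is unique up to units. The ideal $I$ is primitive precisely when $\bm v$ is primitive. Its norm $n=|\Nm\alpha|/\Nm\fa$ is the absolute value of an integral quadratic form in $\bm v$, so $(n,2\Delta)=1$ is a congruence condition on $\bm v$.

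To account for the units we attach a weight $\chi(\alpha)$ to $\alpha$. If $\Delta<0$, we take $\chi=1/\#\cO^\times$. If $\Delta>0$, let $\omega>1$ be the fundamental unit of $\cO$. We then take $\chi(\alpha)=\chi_0(\log|\alpha/\alpha^\iota|)$, where $\chi_0$ is smooth and compactly supported, with $\sum_{j\in\Z}\chi_0(y+2j\log\omega)=\frac12$ for all $y$. In both cases the weights of the associates of $\alpha$ sum to $1$. Moreover,
\[
w(n/X)\chi(\alpha)=W(\bm v/U),
\]
where $U$ is a large constant multiple of $\sqrt X$, and $W$ is smooth and supported in $[-1,1]^2$, with $\|W\|_{C^7}\ll\|w\|_{C^7}$. On the support we have $|\alpha|\asymp|\alpha^\iota|\asymp\sqrt X$. In particular $\Nm\alpha$ stays away from $0$, and we may treat its two signs separately.

Define integral forms $F,G$ of degree $k$ by
\[
\beta=\alpha^k=F(\bm v)\beta_1+G(\bm v)\beta_2.
\]
At a common complex zero of $F$ and $G$, both $v_1\alpha_1+v_2\alpha_2$ and $v_1\alpha_1^\iota+v_2\alpha_2^\iota$ would vanish, which forces $\bm v=\bm0$. So $F$ and $G$ are coprime.

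By \eqref{eq:power}, the ideal $\fa^k=\beta(I^k)^\iota/N$ has the basis $\beta,\beta'$, where $\beta'=\beta(\nu-\sqrt\Delta)/N$. Write $\beta=a\beta_1+b\beta_2$ and $\beta'=a'\beta_1+b'\beta_2$, so that $ab'-a'b=\sigma\in\{\pm1\}$. The identity
\[
\sigma(\beta_1\beta_2^\iota-\beta_1^\iota\beta_2)=\beta(\beta')^\iota-\beta^\iota\beta'=\frac{2\sqrt\Delta\,\Nm\beta}{N}
\]
shows that $\sigma$ depends only on the sign of $\Nm\alpha$. Apart from $O(1)$ vectors $\bm v$, we have $a=F(\bm v)\ne0$, and then
\[
\frac{\nu-\sqrt\Delta}N=\frac{\beta'}\beta=\frac{a'}a+\frac{\sigma\beta_2}{a\beta}.
\]
We average this equation with its conjugate and use $a'b\equiv-\sigma\bmod a$. The outcome is
\[
\frac\nu N\equiv-\sigma\theta(\bm v)+O(X^{-k/2})\bmod1.
\]
The error term contributes $O(\|w\|_{C^7}|h|X^{1-k/2})=O(\|w\|_{C^7}X^{1/8})$ to our sum. Theorem \ref{th:forms} applies to what remains, with $d=2k$ and $\eta=2\delta_k$. This proves the first part of Theorem \ref{th:roots}.

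Next let $0<|h|\le X^{1/16}$ and $Z=X^{\delta_k/8}$. We discard the moduli with $n\ll\sqrt X$, apply a smooth dyadic partition to the rest, and smooth the cutoff at $X$ over a length $X/Z$. Since $\rho_0(n^k)\ll n^\eps$, we obtain
\begin{equation}\label{eq:sharp}
\sum_{\substack{n\le X\\ (n,2\Delta)=1}}\rho_h(n^k)\ll X^{\eps}\big(X^{1/2}+X/Z+Z^7X^{1-\delta_k}\big)\ll X^{1-\delta_k/8+\eps}.
\end{equation}
The total number of roots is the number of primitive ideals of norm at most $X$ and prime to $2\Delta$, which is $\asymp X$. The discrepancy bound now follows from the Erd\H os--Tur\'an inequality.

\section{Proof of the corollaries}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{cor:kloos}]
Let $(c,2ab)=1$. In the definition of $S(a,b;c^2)$, write the variable as $y(1+cz)$ and sum over $z\bmod c$. Only the classes with $ay^2\equiv b\bmod c$ survive. Lifting these to roots modulo $c^2$ and putting $\nu=ay$, we recover Sali\'e's formula
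\[
\frac{S(a,b;c^2)}c=\sum_{\substack{\nu\bmod c^2\\ \nu^2\equiv ab\bmod c^2}}e\left(\frac{2\nu}{c^2}\right).
\]
If $ab$ is not a square, then \eqref{eq:sharp} gives the bound $O(X^{1-1/96+\eps})$.

Suppose that $ab=r^2$ with $r\ge1$. The roots correspond to the coprime factorisations $c=c_1c_2$, through $\nu\equiv r\bmod c_1^2$ and $\nu\equiv-r\bmod c_2^2$. Interchanging the factors changes the sign of $\nu$. Writing $\bar c_2$ for the inverse of $c_2$ modulo $c_1^2$, we have $2\nu/c^2\equiv4r\bar c_2^{\,2}/c_1^2-2r/c^2\bmod1$. Our sum is therefore
\[
2\operatorname{Re}\sum_{\substack{c_1<c_2,\ c_1c_2\le X\\ (c_1,c_2)=(c_1c_2,2r)=1}}e\left(\frac{4r\bar c_2^{\,2}}{c_1^2}\right)+O(1).
\]
The terms with $c_1=1$ contribute $\kappa X+O(1)$. Let $Y=X^{1/2-1/382}$.

For $1<c_1\le Y$, we remove the condition $(c_2,2r)=1$ by M\"obius inversion and complete the sum over $c_2$. This leads to the sums
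\[
T(A,B)=\sum_{\substack{y\bmod c_1^2\\ (y,c_1)=1}}e\left(\frac{Ay^2+B\bar y}{c_1^2}\right),\qquad (2A,c_1)=1,
\]
which are among those studied in \cite[\S3]{BV}. The substitution used above shows that $|T(A,B)|$ is at most $c_1$ times the number of units $y\bmod c_1$ with $2Ay^3\equiv B\bmod c_1$. Hence $T(A,0)=0$ and $T(A,B)\ll c_1^{1+\eps}$. The sum over $c_2$ is thus $O(c_1^{1+\eps})$, whatever its length. This range contributes $O(Y^{2+\eps})=O(X^{1-1/191+\eps})$.

The pairs with $c_1>Y$ lie in a difference of two convex subsets of $[0,U]^2$, where $U=X/Y$. We apply Theorem \ref{th:forms} with $F=x_1^2$, $G=x_2^2$ and $h=4r$. The contribution is $O(U^{2-1/48+\eps})=O(X^{1-1/191+\eps})$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pell}]
We take $\Delta=-1$, and note that $\rho_0(u^2)=0$ for even $u$. Let $R(X,Y)$ be the number of pairs of positive integers with $u\le Y$, $t\le uX$ and $u^2\mid t^2+1$. We claim that, for fixed $\theta_0<12/11$,
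\begin{equation}\label{eq:RXY}
R(X,Y)=\frac X\pi\log Y+O(X)\qquad(1\le Y\le X^{\theta_0}).
\end{equation}
We have
\[
\sum_{u\ge1}\frac{\rho_0(u^2)}{u^s}=\frac{\zeta(s)L(s,\chi_{-4})}{(1+2^{-s})\zeta(2s)},
\]
with residue $1/\pi$ at $s=1$. It is standard that $\sum_{u\le Y}\rho_0(u^2)=Y/\pi+O(Y^{3/4})$. For each $u$, the number of $t$ is $\rho_0(u^2)(X/u+O(1))$. This proves \eqref{eq:RXY} for $Y\le X$.

For $X<u\le Y$ we use a smooth dyadic partition of unity $w(u/U)$. Let $Z=X^{\eps_0}$, with $\eps_0>0$ small in terms of $\theta_0$. Choose smooth functions $0\le\psi_-\le\mathbf 1_{(0,1]}\le\psi_+$, supported in $[-1,2]$, with integrals $1+O(1/Z)$ and $j$th derivatives $O_j(Z^j)$. For $\psi=\psi_\pm$, Poisson summation gives
\[
\sum_uw\left(\frac uU\right)\sum_{\substack{t\in\Z\\ u^2\mid t^2+1}}\psi\left(\frac t{uX}\right)=\sum_{h\in\Z}\sum_uw\left(\frac uU\right)\frac Xu\,\hat\psi\left(\frac{hX}u\right)\rho_h(u^2).
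\]
The terms with $|h|>Z^2U/X$ are negligible. The other non-zero $h$ satisfy $|h|\le U^{1/8}$. For each of them the weight, as a function of $u/U$, has $C^7$-norm $O(Z^{14}X/U)$. By Theorem \ref{th:roots}, their total contribution is
\[
O(Z^{16}U^{11/12+\eps})=O(X/Z).
\]
For a lower bound we sum over the pieces supported in $(X,Y]$, and for an upper bound over those that meet it. The two collections differ by $O(1)$ pieces, each having main term $O(X)$. The terms with $h=0$ now yield \eqref{eq:RXY}.

The number of solutions $(t,u,D)$ with $D\le y$ and $u\le Y$ lies between $R(\sqrt y-1,Y)$ and $R(\sqrt y,Y)$. Any solution has $u\sqrt D<t+u\sqrt D<2u\sqrt D$. So for $y/2<D\le y$, the condition $t+u\sqrt D\le D^{1/2+\alpha}$ follows from $u\le\frac12(y/2)^\alpha$ and implies $u\le y^\alpha$. By \eqref{eq:RXY}, the number of solutions satisfying this condition with $y/2<D\le y$ is
\[
\frac\alpha\pi\big(\sqrt y-\sqrt{y/2}\big)\log y+O(\sqrt y).
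\]
The solutions for a given $D$ are the odd powers of the least one, which exceeds $\sqrt D$. As $\alpha<1$, no $D$ is counted twice. Summing over $y=x/2^j$ gives the corollary.
\end{proof}

\end{document}
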